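# Tame class field theory and Suslin homology without resolution of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geisser and Schmidt determined the kernel of the tame reciprocity map of a singular variety over a finite field, assuming resolution of singularities. We prove their theorem unconditionally and extend the underlying duality to all degrees: with arbitrary coefficients $\mathbb Z/m$, Weil–Suslin homology is finite and dual to tame cohomology. Over an algebraically closed field we obtain the comparison of Suslin cohomology with tame cohomology conjectured by Hübner and Schmidt. The main new tool is a rigidity theorem for $p$-torsion presheaves with transfers in characteristic $p$.

## 1. Introduction

A *variety* is a separated scheme of finite type over a field of characteristic $p>0$. Write $C_\bullet(X)=\mathrm{Cor}(\Delta^\bullet,X)$ for the Suslin complex and $H^S_n(X,A)$ for the homology of $C_\bullet(X)\otimes A$. Write $H^n_t$ for the cohomology of the tame site of $X$ over the base field [HS], and $M^\vee$ for the Pontryagin dual.

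Let $X$ be a variety over a finite field $\mathbb F$, with base change $\bar X$ to $\bar{\mathbb F}$. Let $\sigma$ be the Frobenius automorphism of $\bar{\mathbb F}/\mathbb F$. Weil–Suslin homology $H_n^{WS}(X,A)$ is the homology of the cone of $1-\sigma$ on $C_\bullet(\bar X)\otimes A$.

### Previous results

For connected $X$, Geisser and Schmidt [GS2, Theorems 1.1, 1.2] construct a surjection
$$\mathrm{rec}_X:H_1^{WS}(X,\mathbb Z)\longrightarrow \Pi_1^{t,\mathrm{ab}}(X)_W .$$
The target is a finitely generated group whose profinite completion is $\pi_1^{t,\mathrm{ab}}(X)$. Let $D(X)$ be the kernel. Assuming a strong form of resolution of singularities in dimension $\le\dim X+1$, they show that $D(X)$ is the maximal divisible subgroup.

The results on the underlying duality are as follows.

* For $m$ prime to $p$, duality with étale cohomology holds in all degrees, by [SV] over algebraically closed fields and by [Ge] and [GS2, Theorem 4.1] over finite fields.
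* Assuming resolution, Geisser [Ge] studied the $p$-part of Suslin homology and proved its birational invariance for smooth varieties. Under the same assumption, [GS1] and [GS2] prove duality with tame cohomology in degree one.
* Hübner and Schmidt [HS] defined tame cohomology in all degrees and proved finiteness results in dimension $\le1$. Assuming resolution, and building on [Hü1], they proved purity and homotopy invariance. Again assuming resolution, they constructed maps from tame to Suslin cohomology over an algebraically closed field, and conjectured that these are isomorphisms. The later results of Koubaa [Ko] and Merici [Me] also assume resolution.
* Tame cohomology with $p$-torsion coefficients has an unconditional description as a colimit over compactifications, by Hübner [Hü2] and Merici–Rülling–Saito [MRS].

### New results

None of the following theorems assumes resolution of singularities.

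**Theorem A.** *For every connected variety $X$ over a finite field, $D(X)$ is the maximal divisible subgroup of $H_1^{WS}(X,\mathbb Z)$. Consequently*
$$H_1^{WS}(X,\mathbb Z)\cong \Pi_1^{t,\mathrm{ab}}(X)_W\oplus D(X),\qquad H_1^{WS}(X,\mathbb Z)^\wedge\xrightarrow{\ \sim\ }\pi_1^{t,\mathrm{ab}}(X).$$

This follows from the degree-one case of the next theorem.

**Theorem B.** *Let $X$ be a variety over $k$, and let $n\ge0$ and $m\ge1$ be arbitrary.*

1. *If $k$ is algebraically closed, there is a natural isomorphism of finite groups $H^n_t(X,\mathbb Z/m)\cong H_n^S(X,\mathbb Z/m)^\vee$.*
2. *If $k$ is finite, there is a natural isomorphism of finite groups $H^n_t(X,\mathbb Z/m)\cong H_n^{WS}(X,\mathbb Z/m)^\vee$.*
3. *In both cases, if $X$ is smooth and $U\subset X$ is open and dense, then $H^n_t(X,\mathbb Z/p^r)\cong H^n_t(U,\mathbb Z/p^r)$.*

Part (1) is the comparison conjectured in [HS]. Their map is defined only under resolution, so we construct ours directly. Remark 5.2 characterizes it.

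We do not prove that $D(X)=0$. The last theorem shows that for proper varieties this is equivalent to an open case of Parshin's conjecture. That conjecture says that $\mathrm{CH}^a(Y,b)_{\mathbb Q}=0$ for $b>0$ and $Y$ smooth and projective over $\mathbb F$.

**Theorem C.** *Consider connected varieties over $\mathbb F$.*

1. *If $X$ is smooth, then $D(X)$ is uniquely divisible and isomorphic to $H_1^S(X,\mathbb Q)$.*
2. *The map $\mathrm{rec}_X$ is bijective for all proper $X$ of dimension $\le d$ if and only if $\mathrm{CH}_0(Y,1)_{\mathbb Q}=0$ for all smooth projective $Y$ of dimension $\le d$.*
3. *Parshin's conjecture alone implies that $\mathrm{rec}_X$ is bijective for all $X$.*

### Method and conventions

We follow the strategy of Suslin and Voevodsky [SV], which combines rigidity with homotopy invariance. Classical rigidity fails at $p$, for example for $\mathbb G_m/p$. We show that it holds on a class of perfect valuation rings (Theorem 4.2). Temkin's inseparable local uniformization connects these rings to smooth varieties. Homotopy invariance is proved by reduction to the same rings (Proposition 3.3).

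Put $\Lambda=\mathbb Z/p^r$. Unless stated otherwise, $k$ is algebraically closed. Let $\mathcal D^{\ge0}$ be the part of the derived $\infty$-category of $\Lambda$-modules with cohomology in degrees $\ge0$. A *sheaf* with values in $\mathcal D^{\ge0}$ is a presheaf satisfying Čech descent. We use two standard facts. Totalizations in $\mathcal D^{\ge0}$ commute with filtered colimits. A map of such sheaves is an equivalence if it induces isomorphisms on cohomology sheaves.

## 2. Test rings

A *test ring* is a valuation ring $V$ such that

* its fraction field $K$ is a perfect extension of $k$ of finite transcendence degree, and
* $V$ contains a strictly henselian valuation ring $V^+$ of $K$ with $k\subset V^+$.

Then $V$ is a localization of $V^+$ and is henselian. Its residue field has the strictly henselian valuation ring $V^+/\mathfrak m_V$. The integral closure of $V$ in an algebraic extension of $K$ is a test ring. So is $k$ itself.

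By Temkin [Te, Theorem 1.3.2] (see also [AD, §4.1]), *a perfect valuation ring containing $k$ is the filtered union of its smooth $k$-subalgebras.* For a presheaf $F$ on varieties, or on smooth varieties, put
$$F(V)=\operatorname{colim}_{A\subset V}F(\operatorname{Spec}A),$$
where $A$ runs over these subalgebras. This is an exact functor of $F$.

Call a finite family $\{Y_i\to X\}$ of morphisms of varieties a *$\tau$-covering* if $\coprod Y_i(V)\to X(V)$ is surjective for every test ring $V$. This defines a topology $\tau$.

**Lemma 2.1.** *Any family $\{Y_i\to X\}$ that is jointly surjective on all test rings contains a $\tau$-covering. Hence a map of $\mathcal D^{\ge0}$-valued presheaves that is an equivalence on test rings becomes an equivalence after $\tau$-sheafification.*

*Proof.* We may assume that $X$ and the $Y_i$ are affine. Suppose that for each finite set $\Sigma$ of indices there is a point $x_\Sigma\in X(V_\Sigma)$ that lifts to no $Y_i$ with $i\in\Sigma$. Choose an ultrafilter containing all the sets $\{\Sigma:i\in\Sigma\}$. The ultraproduct $V^+\subset V$ of the pairs $V_\Sigma^+\subset V_\Sigma$ satisfies all the conditions on a test ring except finiteness of the transcendence degree. Intersecting with relatively algebraically closed subfields writes $V$ as a filtered union of test rings.

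Therefore the point $(x_\Sigma)\in X(V)$ lifts to some $Y_i$. By Łoś's theorem almost all $x_\Sigma$ lift to $Y_i$, a contradiction. It follows that an abelian presheaf vanishing on test rings has zero sheafification, which gives the second assertion. ∎

For any variety $X$, let $\Lambda_{tr}(X)=\mathrm{Cor}(-,X)\otimes\Lambda$. This is a presheaf with transfers on smooth varieties.

**Lemma 2.2.** *Let $V$ be a test ring with fraction field $K$. Let $\bar V$ be its integral closure in $\bar K$, and put $\Gamma=\mathrm{Gal}(\bar K/K)$. Then, naturally in $X$,*
$$\Lambda_{tr}(X)(V)=\Lambda[X(\bar V)]^\Gamma .$$

*Proof.* It suffices to prove this with integral coefficients. Since $K$ is perfect, the group of zero-cycles on $X_K$ is $\mathbb Z[X(\bar K)]^\Gamma$. For smooth $A\subset V$, taking generic fibres and extending scalars gives compatible injections
$$\mathrm{Cor}(\operatorname{Spec}A,X)\hookrightarrow\mathbb Z[X(\bar K)]^\Gamma.$$
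A correspondence is finite over $A$, so its image is supported on the subset $X(\bar V)\subset X(\bar K)$.

Conversely, a point $x\in X(\bar V)$ lies in an affine open of $X$, and its coordinates are integral over $V$. For large $A$ the coordinates are integral over $A$, and the closed point of $X_K$ defined by $x$ descends to $\operatorname{Frac}A$. The closure of the descended point is then finite over $A$. This correspondence maps to the orbit sum of $x$. ∎

Recall from [HS, §2] that an étale covering $\{Y_i\to X\}$ is *tame* if every pair $(x,v)$, with $x\in X$ and $v$ a valuation of $k(x)$ trivial on $k$, has a tamely ramified lift to some $Y_i$. Tamely ramified means that the extension of strict henselizations has degree prime to $p$.

**Lemma 2.3.** *Let $\{Y_i\to X\}$ be a $\tau$-covering or a tame covering by varieties, and put $Y=\coprod Y_i$. Then the complex*
$$\cdots\to\Lambda_{tr}(Y\times_XY)\to\Lambda_{tr}(Y)\to\Lambda_{tr}(X)\to0$$
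*is exact on every test ring $V$. Here $\Lambda_{tr}$ takes disjoint unions to direct sums.*

*Proof.* For $x\in X(\bar V)$, let $\Gamma_x$ be its stabilizer and $Y_x\subset Y(\bar V)$ its set of lifts. By Lemma 2.2, the complex evaluated on $V$ is the direct sum, over the orbits of points $x$, of the complexes
$$\cdots\to\Lambda[Y_x^2]^{\Gamma_x}\to\Lambda[Y_x]^{\Gamma_x}\to\Lambda\to0 .$$
An element $e\in\Lambda[Y_x]^{\Gamma_x}$ of degree one gives a contracting homotopy $c\mapsto e\otimes c$. It therefore suffices to find a finite $\Gamma_x$-stable subset of $Y_x$ of cardinality prime to $p$.

The point $x$ is defined over the test ring $V'=\bar V^{\Gamma_x}$. For a $\tau$-covering it lifts to $Y(V')$, so $Y_x$ has a fixed point.

Now take a tame covering. The residue field of $V'$ carries a strictly henselian valuation, so the closed fibre of $Y\times_X\operatorname{Spec}V'$ has a point of degree prime to $p$. Since $V'$ is henselian, this point lies on an open subscheme that is finite étale of the same degree over $V'$. The $\bar V$-points of that subscheme form the required subset. ∎

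## 3. Cohomology of compactifications

For a morphism $Y\to S$ of quasi-compact quasi-separated $\mathbb F_p$-schemes, put
$$T(Y/S)=\operatorname*{colim}_{Y\to P\to S}R\Gamma_{\text{ét}}(P,\Lambda).$$
Here $P$ runs over the factorizations with $P\to S$ proper and of finite presentation. These form a category with finite limits, so the colimit is filtered. The functor $T$ is contravariant in the arrow $Y\to S$ and has three formal properties.

**(a)** It takes cofiltered limits of arrows with affine transition maps to colimits. This follows from the limit theorems for finitely presented schemes and for étale cohomology.

**(b)** Given $Y\to S'\to S$ with $S'\to S$ proper and finitely presented, we have $T(Y/S)=T(Y/S')$. Indeed, the forgetful functor between the index categories has the right adjoint $P\mapsto P\times_SS'$.

**(c)** The absolute Frobenius acts as the identity on étale cohomology, hence on $H^*T(Y/S)$. By (a), $T(Y/S)=T(Y_{\rm perf}/S_{\rm perf})$. In particular, base change along $S_{\rm perf}\to S$ does not change $T$.

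Now let $Y\to S$ be a morphism of varieties over any field of characteristic $p$. A *compactification* is a factorization in which $Y\to P$ is a schematically dense open immersion. Compactifications are cofinal by Nagata's theorem.

We use two results of Raynaud and Gruson [RG, 5.2.2, 5.7.12]. Let $W\to P$ be a morphism of varieties and $U\subset P$ an open subset.

* **(RG1)** If $W$ is flat over $U$, there is a blow-up of $P$ with centre outside $U$ over which the strict transform of $W$ is flat.
* **(RG2)** If $W\to P$ is proper and is an isomorphism over $U$, some blow-up of $P$ with centre outside $U$ factors through $W$.

**Lemma 3.1.** *Let $S'\to S$ be étale. The base changes of compactifications of $Y/S$ are cofinal among the compactifications of $Y_{S'}/S'$.*

*Proof.* Fix a compactification $P$ of $Y/S$, and let $W$ be one of $Y_{S'}/S'$. We may assume that $W$ maps to $P_{S'}$. Then $W\to P$ is flat over $Y$. By (RG1) there is a compactification $P_1\to P$ over which the strict transform $W_1$ is flat.

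The map $W_1\to(P_1)_{S'}$ is proper. It is flat because its target is étale over $P_1$. It is an isomorphism over the dense open $Y_{S'}$, and hence it is an isomorphism. Thus $(P_1)_{S'}$ maps to $W$. ∎

**Lemma 3.2.** *Let $\pi:X'\to X$ be a proper morphism of varieties over $S$ that is an isomorphism outside a closed subscheme $Z\subset X$. Put $Z'=\pi^{-1}Z$. Then $T(-/S)$ takes this abstract blow-up square to a cartesian square.*

*Proof.* Consider the cofiltered system of morphisms $\bar\pi:P'\to P$ of compactifications that extend $\pi$. For each of them, $\bar\pi^{-1}X=X'$. Let $Q$ and $Q'$ be the schematic closures of $Z$ and $Z'$, and put $W=\bar\pi^{-1}Q$.

A compactification $P_1\to P$ determines a later stage $\bar\pi_1:P_1'\to P_1$, where $P_1'$ is the schematic closure of $X'$ in $P'\times_PP_1$. We write $Q_1$ and $W_1$ for the corresponding subschemes at that stage.

Each of $P,P',Q,Q'$ runs through a cofinal system of compactifications. For $Q$ and $Q'$ this follows from (RG2), by blowing up the same centre in $P$ or $P'$. So it suffices to show that both maps of relative étale cohomology groups
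$$H^n(P,Q)\xrightarrow{\ a\ }H^n(P',W)\xrightarrow{\ b\ }H^n(P',Q')$$
become bijective in the colimit. For each we construct an inverse up to transition maps.

*The map $a$.* Apply (RG2) over $P\setminus Q$ with $U=X\setminus Z$, and take the closure of the centre in $P$. This gives a compactification $P_1\to P$ such that $\bar\pi_1$ is an isomorphism outside the preimage $R$ of $Q$. By proper base change, $H^n(P_1,R)\cong H^n(P_1',\bar\pi_1^{-1}R)$. The required inverse is
$$H^n(P',W)\to H^n(P_1',\bar\pi_1^{-1}R)\cong H^n(P_1,R)\to H^n(P_1,Q_1).$$

*The map $b$.* It suffices to find $P_1$ such that $W_1$ maps into $Q'$ as a set. After a blow-up, $P\setminus X$ is defined by an invertible ideal $J$. By schematic density, $J$ remains invertible on $P'$ and at all later stages.

Let $I$ and $I'$ be the ideals of $Q$ and $Q'$. The ideals $I'$ and $I\mathcal O_{P'}$ agree on $X'$, so $J^eI'\subset I\mathcal O_{P'}$ for some $e$. Let $P_1$ be the blow-up of $I+J^{e+1}$. On $Q_1$ the ideal $I$ vanishes, while $J$ is nowhere nilpotent. Hence $J^{e+1}$ generates the exceptional ideal near $Q_1$.

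Near $W_1$ we therefore have $J^eI'\mathcal O_{P_1'}\subset J^{e+1}\mathcal O_{P_1'}$, and so $I'\mathcal O_{P_1'}\subset J\mathcal O_{P_1'}$. Thus the points of $W_1\setminus X'$ map into $Q'$. The remaining points of $W_1$ lie in $Z'$. ∎

We return to an algebraically closed field $k$ and write $T(X)=T(X/k)$.

**Proposition 3.3.** *The presheaf $T$ is a $\tau$-sheaf, and $T(X)\simeq T(X\times\mathbb A^1)$ for every variety $X$.*

*Proof.* Fix a compactification $P_0$ of $X$. For a variety $Y$ over $X$, define a presheaf on varieties $S$ over $P_0$ by
$$T_Y(S)=T(Y\times_{P_0}S/S).$$
By (b), $T_Y(P_0)=T(Y)$.

By Lemma 3.1, the restriction of $T_Y$ to étale $S$-varieties $S'$ is a filtered colimit of sheaves $S'\mapsto R\Gamma(P\times_SS',\Lambda)$. So $T_Y$ satisfies étale descent. By (b) and Lemma 3.2, it takes abstract blow-up squares to cartesian squares. It is therefore a sheaf for the eh-topology, which is generated by these two kinds of coverings (see [Vo] for the descent criterion).

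Strictly henselian valuation rings form a conservative family of points for the eh-topology [GK, Theorems 2.3, 2.6]. As in Lemma 2.1, those of finite transcendence degree suffice. By (a), the stalk of $T_Y$ at $\operatorname{Spec}V^+\to P_0$ is $T(Y_{V^+}/V^+)$. By (c), we may assume that $V^+$ is perfect.

The scheme $X_{V^+}$ is a quasi-compact open subset of $\operatorname{Spec}V^+$. If it is empty, all these stalks vanish. Otherwise it equals $\operatorname{Spec}V$ for a test ring $V\supset V^+$.

*Descent.* Clearly $T$ takes finite disjoint unions to products. Let $Y\to X$ be a $\tau$-covering with Čech nerve $Y_\bullet$. The map $Y_{V^+}\to\operatorname{Spec}V$ has a section. Hence $T_X\to\operatorname{Tot}T_{Y_\bullet}$ is an equivalence on all stalks, and so it is an equivalence. Now evaluate at $P_0$.

*Homotopy invariance.* The valuative criterion of properness gives $T(V/V^+)=R\Gamma(V^+,\Lambda)=\Lambda$. So it suffices to prove $T(\mathbb A^1_V/V^+)=\Lambda$.

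Given a factorization $\mathbb A^1_V\to P$, replace $P$ by the reduced closure of the image of $\mathbb A^1_V$ in $P\times\mathbb P^1$. Then $P$ is integral, proper and flat over $V^+$, hence finitely presented [RG, 3.4.7]. Its generic fibre is $\mathbb P^1_K$, and its special fibre is a proper curve over an algebraically closed field. Proper base change and Artin–Schreier theory give $H^n(P,\Lambda)=0$ for $n\ge2$. Also $H^0(P,\Lambda)=\Lambda$.

Let $P'\to P$ be a $\Lambda$-torsor. A $K$-point of $P$ extends to $V^+$, and therefore lifts to $P'$. Since $\mathbb P^1_{\bar K}$ is simply connected, the torsor is trivial over $\mathbb P^1_K$. Since $\mathbb A^1_V$ is normal, a trivialization over $\mathbb A^1_K$ extends to $\mathbb A^1_V$. Thus $\mathbb A^1_V\to P$ factors through the proper scheme $P'$, on which the class of the torsor vanishes. ∎

The next proof is a variant of the Hochster–Huneke method of killing cohomology by finite covers; compare [Bh].

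**Lemma 3.4.** *Let $A$ be a henselian local $k$-algebra whose residue field $\kappa$ has a strictly henselian valuation ring $\kappa^+\supset k$. Then $T(\operatorname{Spec}A)=\Lambda$.*

*Proof.* By dévissage we may take $\Lambda=\mathbb F_p$. Let $A^+\subset A$ be the preimage of $\kappa^+$. It is a local ring. By Hensel's lemma, every equation $\beta^p-\beta=b$ with $b\in A^+$ has a solution in $A^+$.

Consider a map $\operatorname{Spec}A\to P$ with $P$ proper over $k$, and a class $\xi\in H^n(P,\mathbb F_p)$. An affine open $U\subset P$ containing the centre of $\kappa^+$ contains the image of $\operatorname{Spec}A$, and $\mathcal O(U)\to A$ lands in $A^+$. By (RG2), some projective compactification of $U$ maps to $P$. So we may assume that $P$ is projective. Choose a finite affine open covering $(U_i)$ of $P$ whose members all contain the image of the closed point of $\operatorname{Spec}A^+$.

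Suppose $n>0$. Represent the image of $\xi$ in $H^n(P,\mathcal O)$ by a Čech cocycle $c$. This image is fixed by Frobenius, so $c^p-c=db$ for a cochain $b=(b_J)$. By Zariski's main theorem, the finite étale cover $\beta_J^p-\beta_J=b_J$ of the intersection $U_J$ extends to a finite morphism $P_J\to P$. The $A^+$-point lifts to every $P_J$.

Let $P'$ be the reduced closure of the image of $\operatorname{Spec}A^+$ in the fibre product of the $P_J$ over $P$. Every irreducible component of $P'$ contains the image of the closed point of $\operatorname{Spec}A^+$. Hence the preimage in $P'$ of every intersection of the $U_i$ is nonempty and connected.

On $P'$ the cocycle $c-d\beta$ equals its own $p$-th power. Its entries are therefore constants in $\mathbb F_p$. It is a coboundary because a simplex is acyclic. So $\xi$ vanishes in $H^n(P',\mathcal O)$. The map $H^n(P',\mathbb F_p)\to H^n(P',\mathcal O)$ is injective, because $P'$ is proper over an algebraically closed field. Hence $\xi$ vanishes on $P'$.

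For $n=0$, replace $P$ by the connected component containing the image of $\operatorname{Spec}A$. ∎

## 4. Rigidity at the characteristic

We use the following results of Suslin and Voevodsky.

* **(V1)** The Nisnevich sheafification of a homotopy invariant presheaf with transfers is a homotopy invariant sheaf with transfers. The Nisnevich cohomology of such a sheaf is homotopy invariant and equals its Zariski cohomology [MVW, 13.1, 13.8, 13.9].
* **(V2)** For such a sheaf $F$ and a smooth connected $X$, the group $F(X)$ is the intersection in $F(k(X))$ of the subgroups $F(\mathcal O_{X,x})$, for $x$ of codimension one [MVW, 24.11].
* **(V3)** Let $S$ be smooth and affine, and let $C\to S$ be a smooth projective curve. Let $B\subset C$ be a divisor that is finite étale over $S$ and has an affine neighbourhood and an affine complement. Then relative zero-cycles on $C\setminus B$ modulo $\mathbb A^1$-homotopy form the relative Picard group $\mathrm{Pic}(C,B)$ [SV, 3.1], [MVW, 7.16].

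For smooth $X$, put $X_r=(X,\mathcal O_X^{1/p^r})$, and let $\phi:X_r\to X$ be the natural $k$-morphism. The variety $X_r$ is smooth.

**Lemma 4.1.** *Let $F$ be a homotopy invariant Nisnevich sheaf of $\Lambda$-modules with transfers. Let $U$ be a dense open subset of a smooth variety $X$, and let $\xi\in F(U)$. Then $\phi^*\xi\in F(U_r)$ extends to $X_r$.*

*Proof.* By (V2) we may work near a point of codimension one. We may thus assume that $Z=X\setminus U$ is a smooth affine divisor, and that the pairs $(X,Z)$ and $(Z\times\mathbb A^1,Z\times0)$ have a common étale neighbourhood [MV, §3, proof of Theorem 2.23].

The obstruction to extending $\xi$ lies in $H^1_Z(X,F)$. Nisnevich excision and (V1) give isomorphisms, compatible with $\phi^*$,
$$H^1_Z(X,F)\cong H^1_{Z\times0}(Z\times\mathbb A^1,F)\cong F(Z\times\mathbb G_m)/F(Z).$$
On $Z\times\mathbb G_m$, the map $\phi$ is the product of $\phi_Z$ and $t\mapsto t^{p^r}$.

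By (V3) applied to $(\mathbb P^1,\{0,\infty\})$, the correspondence $t\mapsto t^N$ on $\mathbb G_m$ is homotopic to $N[\mathrm{id}]-(N-1)[1]$. Hence $t\mapsto t^{p^r}$ acts on the last quotient as multiplication by $p^r$, which is zero. So $\phi^*$ kills the obstruction. ∎

**Theorem 4.2 (rigidity).** *Let $F$ be a homotopy invariant presheaf of $\Lambda$-modules with transfers. Then $F(k)\to F(V)$ is bijective for every test ring $V$.*

*Proof.* The map is injective because every smooth subalgebra of $V$ has a $k$-point. Test rings are henselian, so by (V1) we may assume that $F$ is a Nisnevich sheaf. Put $R=V^+$.

**Step 1: $F(R)\to F(V)$ is surjective.** An element of $F(V)$ comes from some $A[1/h]\subset V$, where $A\subset R$ is smooth and $h\in A$. By Lemma 4.1 it comes from $A^{1/p^r}$. This ring is contained in the perfect ring $R$.

It remains to prove that $a^*\xi\in F(k)$ for every smooth $X$, every $\xi\in F(X)$ and every $a\in X(R)$. We use induction on $d=\dim X$; the case $d=0$ is trivial. We may assume that $X$ is affine and connected.

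**Step 2: the assertion holds for $a\in U(R)$, for a suitable dense open $U\subset X$.** By [SGA4, XI, 3.3], some dense open $U$ is an elementary fibration. This means that $U=C\setminus B$, where $C\to S$ is a smooth projective curve with geometrically connected fibres, $S$ is smooth of dimension $d-1$, and $B\to S$ is finite étale and surjective.

Let $\mathcal J$ be the Jacobian of $C/S$. Shrink $S$ so that (V3) applies and all geometric fibres of $\mathcal J[p]\to S$ have the same number $N$ of points. Choose an étale surjection $S'\to S$ and an $S$-morphism $S'\to U$.

Let $a\in U(R)$. Its image in $S(R)$ lifts to $S'$, because $R$ is strictly henselian. This gives a second point $a'\in U(R)$ over the same point of $S(R)$. Since $a'$ factors through $S'$, we have $a'^*\xi\in F(k)$ by induction.

Apply (V3) over the smooth subalgebras of $R$ and pass to the colimit. Pulling back $\xi$ then defines a homomorphism $\mathrm{Pic}(C_R,B_R)\to F(R)$ that sends $[a]-[a']$ to $a^*\xi-a'^*\xi$. As $p^rF=0$, it suffices to show that the degree-zero subgroup $\mathrm{Pic}^0(C_R,B_R)$ is $p$-divisible.

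There is an exact sequence
$$\mathcal O(B_R)^\times\to\mathrm{Pic}^0(C_R,B_R)\to \mathcal J(R)\to0 .$$
The first group is a product of copies of $R^\times$. It is $p$-divisible because $R$ is perfect.

For $j\in\mathcal J(R)$, the scheme $[p]^{-1}(j)$ is finite flat over $R$ and has $N$ points in each geometric fibre. As $R$ is strictly henselian, this scheme has $N$ connected components. Each meets the generic fibre, by flatness, and so has exactly one geometric point there. That point is rational because $\operatorname{Frac}R$ is perfect. It extends to an $R$-point by properness. Hence $\mathcal J(R)$ is $p$-divisible, and Step 2 follows.

**Step 3: moving an arbitrary $a\in X(R)$ into $U$.** Let $x$ be a closed point of $X$ that is a specialization of the image of the closed point of $\operatorname{Spec}R$. Then $a$ factors through $\operatorname{Spec}\mathcal O_{X,x}$.

Write $X=P\setminus\{t_0=0\}$, where $P$ is the closure of $X$ in a projective space. The quadrics through $x$ define an immersion of $P\setminus\{x\}$ and generate the maximal ideal at $x$. By Bertini's theorem, $d$ general such quadrics $q_1,\dots,q_d$ cut out a finite reduced subscheme of $P$ contained in $U\cup\{x\}$. Hence
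$$g=(q_1/t_0^2,\dots,q_d/t_0^2):X\to\mathbb A^d$$
is finite and flat, is étale over a neighbourhood of $0=g(x)$, and satisfies $g^{-1}(0)\subset U\cup\{x\}$.

The base change of $g$ along $\operatorname{Spec}\mathcal O_{X,x}\to\mathbb A^d$ is finite étale. It is the disjoint union of the diagonal section and a semilocal scheme. The closed points of that semilocal scheme map into $U$, so the whole of it does.

Consequently the base change of $g$ along $g\circ a$ is a disjoint union of sections $a,a_1,\dots,a_s$ with $a_i\in U(R)$. If ${}^tg\in\mathrm{Cor}(\mathbb A^d,X)$ denotes the transposed graph, then
$$a^*\xi+\sum_i a_i^*\xi=(g\circ a)^*({}^tg)^*\xi .$$
The right side lies in $F(k)$ because $F(\mathbb A^d)=F(k)$. Each $a_i^*\xi$ lies in $F(k)$ by Step 2. Hence so does $a^*\xi$. ∎

## 5. Proof of Theorem B

For $m$ prime to $p$, tame and étale cohomology agree [HS, Proposition 8.1], and the theorem follows from [SV] and [GS2, Theorem 4.1]. So let $m=p^r$.

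**Proposition 5.1.** *For varieties $X$ over an algebraically closed field $k$, there are natural equivalences*
$$R\Gamma_t(X,\Lambda)\simeq T(X)\simeq\operatorname{Hom}(C_\bullet(X),\Lambda).$$

The first equivalence is essentially contained in [Hü2] and [MRS]. The proof below recovers it.

*Proof.* Let $\mathcal A$ be the category of presheaves of $\Lambda$-modules with transfers. For a test ring $V$, define $I_V\in\mathcal A$ by $I_V(U)=\Lambda_{tr}(U)(V)^\vee$. Then
$$\operatorname{Hom}_{\mathcal A}(F,I_V)=F(V)^\vee,$$
because both sides take colimits to limits and agree on representable presheaves. In particular $I_V$ is injective.

Every $F$ has a map to a product of objects $I_V$ that is injective on all test rings. To construct it, take one factor for each isomorphism class of $V$ and each element of $F(V)^\vee$. Applying this to $\Lambda$ and then to successive cokernels gives a complex
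$$0\to\Lambda\to I^0\to I^1\to\cdots$$
that is exact on test rings, and in which each $I^n$ is a product of objects $I_V$.

For a complex $F_\bullet$ in $\mathcal A$ in homological degrees $\ge0$, let $\Phi(F_\bullet)$ be the total complex of $\operatorname{Hom}(F_\bullet,I^\bullet)$. By construction:

$(\ast)$ *$\Phi$ takes maps that are quasi-isomorphisms on all test rings to quasi-isomorphisms.*

**Step 1: identification with tame cohomology.** Put $E(X)=\Phi(\Lambda_{tr}X)$ for any variety $X$. By Lemma 2.3 and $(\ast)$, $E$ is a sheaf for both $\tau$ and the tame topology. On smooth varieties $E=I^\bullet$, so the map $\Lambda\to E$ from the constant presheaf is an equivalence on test rings.

By Proposition 3.3 and Lemma 3.4, $T$ is also a $\tau$-sheaf, and $\Lambda\to T$ is also an equivalence on test rings. By Lemma 2.1, both $E$ and $T$ are the $\tau$-sheafification of $\Lambda$. Hence $E\simeq T$, and $T$ is a tame sheaf.

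The stalks for the tame topology are the values on tame henselizations [HS, §2]. These are henselian local rings whose residue fields carry strictly henselian valuations trivial on $k$. By Lemma 3.4, $\Lambda\to T$ is an equivalence on these stalks. Thus $T\simeq R\Gamma_t(-,\Lambda)$.

**Step 2: passage to the Suslin complex.** This step follows [SV, §7]. Put $C_nF=F(-\times\Delta^n)$. By Step 1 and Proposition 3.3, the map $I^\bullet\to C_1I^\bullet$ is a quasi-isomorphism. Its two left inverses $e_0,e_1$, given by evaluation at $0$ and $1$, therefore agree in $D(\mathcal A)$.

We have $H^n\Phi(G)=\operatorname{Hom}_{D(\mathcal A)}(G,I^\bullet[n])$, and the functor $C_1$ is exact. It follows that $e_0,e_1:C_1G\to G$ induce the same map on $H^*\Phi$, for every $G\in\mathcal A$.

Let $s:F\to C_1F$ be the natural map, so that $e_0s=\mathrm{id}$. Multiplication on $\mathbb A^1$ gives a map $h:C_1F\to C_1C_1F$ with $e_0h=se_0$ and $e_1h=\mathrm{id}$. Hence $\Phi(s)$ is a quasi-isomorphism. By iteration, so is $\Phi(C_nF)\to\Phi(F)$ for every $n$. The first-quadrant spectral sequence gives
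$$\Phi(C_\bullet F)\simeq\Phi(F).$$

**Step 3: rigidity.** The homology presheaves of $C_\bullet F$ are homotopy invariant. By Theorem 4.2, the map from the complex of constant presheaves $C_\bullet F(k)$ to $C_\bullet F$ is a quasi-isomorphism on test rings. By $(\ast)$,
$$\Phi(C_\bullet F)\simeq\operatorname{Hom}_\Lambda(C_\bullet F(k),I^\bullet(k)).$$
Since $k$ is a test ring, $I^\bullet(k)$ is an injective resolution of the injective $\Lambda$-module $\Lambda$. The right side is therefore equivalent to $\operatorname{Hom}_\Lambda(C_\bullet F(k),\Lambda)$. Now take $F=\Lambda_{tr}X$. ∎

**Remark 5.2.** The proof shows that the dual of the degree map, $\Lambda\to\operatorname{Hom}(C_\bullet(-),\Lambda)$, exhibits its target as the tame sheafification of $\Lambda$. Up to homotopy, our comparison is therefore the only map of presheaves of complexes $R\Gamma_t(-,\Lambda)\to\operatorname{Hom}(C_\bullet(-),\Lambda)$ that is the identity on $\operatorname{Spec}k$. This description, and the analogous one for $T$, show that the equivalences of Proposition 5.1 are compatible with automorphisms of $k$.

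**Proof of B(1).** Only finiteness remains. Suppose first that $k$ is countable. Then $X$ has countably many compactifications $P$ up to isomorphism, and each group $H^n(P,\Lambda)$ is finite. So $H^nT(X)$ is countable. It is also the profinite group $H_n^S(X,\Lambda)^\vee$. A countable profinite group is finite.

In general, $X$ descends to a variety $X_0$ over a countable algebraically closed subfield $k_0$. The field $k$ is a filtered union of algebraically closed fields of finite transcendence degree over $k_0$, and these are test rings over $k_0$. Theorem 4.2, applied to $H_n(C_\bullet\Lambda_{tr}X_0)$, gives $H_n^S(X,\Lambda)=H_n^S(X_0,\Lambda)$, which is finite. ∎

**Proof of B(2).** Let $X$ be defined over $\mathbb F$. Finite constant field extensions are tame coverings, and tame cohomology commutes with passage to their limit [HS, Theorem 4.7]. Galois descent therefore identifies $R\Gamma_t(X,\Lambda)$ with the fibre of $1-\sigma$ on $R\Gamma_t(\bar X,\Lambda)$.

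By Proposition 5.1 and Remark 5.2, this fibre is dual to the cone of $1-\sigma$ on $C_\bullet(\bar X)\otimes\Lambda$. This gives the isomorphism. Finiteness follows from (1). ∎

**Proof of B(3).** By Galois descent we may assume that $k$ is algebraically closed. On smooth varieties, $H^n_t(-,\Lambda)=H^n(I^\bullet)$ is a homotopy invariant presheaf with transfers. Let $\mathcal H^n$ be its Nisnevich sheafification.

By property (c) of $T$, the map $\phi^*$ is bijective on $H^n_t$. Since $\phi$ identifies small Nisnevich sites, $\phi^*$ is also bijective on $\mathcal H^n$. Lemma 4.1 and (V2) now show that $\mathcal H^n(X)=\mathcal H^n(U)$ whenever $U$ is open and dense in a smooth $X$.

So $\mathcal H^n$ is flasque in the Zariski topology. By (V1) it has no higher Nisnevich cohomology. The descent spectral sequence gives
$$H^n_t(X,\Lambda)=\mathcal H^n(X)=\mathcal H^n(U)=H^n_t(U,\Lambda).\qquad∎$$

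## 6. Class field theory

Write $H(X)=H_1^{WS}(X,\mathbb Z)$ and $\Pi=\Pi_1^{t,\mathrm{ab}}(X)_W$.

**Proof of Theorem A.** By [HS, Proposition 5.2], we have $H^1_t(X,\mathbb Z/m)=\operatorname{Hom}(\pi_1^{t,\mathrm{ab}}(X),\mathbb Z/m)$. By Theorem B(2), the finite groups $H_1^{WS}(X,\mathbb Z/m)$ and $\Pi/m$ therefore have the same order. The group $H(X)/m$ injects into the first and, via $\mathrm{rec}_X$, surjects onto the second. Thus $\mathrm{rec}_X$ induces
$$H(X)/m\xrightarrow{\ \sim\ }\Pi/m\qquad\text{for all }m\ge1 .$$
This proves the assertion on completions.

Since $\Pi$ is finitely generated, it also follows that $D(X)=\bigcap_m mH(X)$. In particular $D(X)$ contains every divisible subgroup.

Let $e\ge1$ annihilate the torsion of $\Pi$. Given $x\in D(X)$ and $m\ge1$, write $x=mey$. Then $\mathrm{rec}_X(y)$ is torsion, so $ey\in D(X)$. Hence $D(X)$ is divisible, and it is therefore a direct summand. ∎

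The same count, using Theorem B(1), removes resolution from the main theorem of [GS1]. Over an algebraically closed field, the surjection $H_1^S(X,\mathbb Z/m)\to\pi_1^{t,\mathrm{ab}}(X)/m$ constructed there is bijective for every $m$.

For Theorem C we use the following transfer. If $f:Y\to X$ is finite flat of degree $N$, flat pull-back of cycles gives a map $f^*$ on Weil–Suslin homology with $f_*f^*=N$.

**Proof of C(1).** We claim that for every prime $\ell$, the exponent of $H_2^{WS}(X,\mathbb Z/\ell^r)$ is bounded independently of $r$.

Suppose $\ell\ne p$. The group is dual to $H^2_{\text{ét}}(X,\mathbb Z/\ell^r)$. As $X$ is smooth, $H^i(\bar X,\mathbb Q_\ell)$ has weights $\ge i$ [De, 3.3.5]. So Frobenius does not have the eigenvalue $1$ for $i>0$. Thus $H^2(X,\mathbb Z_\ell)$ and $H^3(X,\mathbb Z_\ell)$ are finite, which gives the claim.

Suppose $\ell=p$. By de Jong [dJ, Theorem 4.1], some dense open subset of $X$ has a finite flat cover that is open and dense in a smooth projective variety $Y$. By Theorem B(3) and the transfer, it suffices to treat $Y$.

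Since $T(\bar Y)=R\Gamma_{\text{ét}}(\bar Y,\Lambda)$, Proposition 5.1 shows that $H_2^{WS}(Y,\Lambda)$ is dual to $H^2_{\text{ét}}(Y,\Lambda)$. The $\mathbb Z_p$-modules $H^i(\bar Y,\mathbb Z_p)$ are finitely generated, and rationally they embed in crystalline cohomology [Il, II.5]. By [KM], Frobenius again does not have the eigenvalue $1$ for $i>0$. The claim follows as before.

The group $H_2^{WS}(X,\mathbb Z/\ell^r)$ surjects onto the $\ell^r$-torsion of $H(X)$. Hence the $\ell$-primary torsion of $D(X)$ has bounded exponent. It is divisible by Theorem A, so it vanishes. Thus $D(X)$ is uniquely divisible.

By the theorem of Schmidt and Spieß, as recalled in [GS2, §1], the composite $H_0^S(X,\mathbb Z)\to H(X)\to\Pi$ is bijective for smooth $X$. So $D(X)$ is isomorphic to the cokernel of the first map, and this cokernel may be computed rationally. There is an exact sequence
$$0\to H_1^S(\bar X,\mathbb Q)_\sigma\to H(X)_{\mathbb Q}\to H_0^S(\bar X,\mathbb Q)^\sigma\to0 .$$
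The automorphism $\sigma$ has finite orbits on $C_\bullet(\bar X)$, and its invariants are $C_\bullet(X)$. The outer terms are therefore $H_1^S(X,\mathbb Q)$ and $H_0^S(X,\mathbb Q)$, and the map from $H_0^S(X,\mathbb Q)$ splits the sequence. Hence $D(X)\cong H_1^S(X,\mathbb Q)$. ∎

**Proof of C(2) and C(3).** Let $Y$ be the complement of a strict normal crossings divisor in a smooth projective variety of pure dimension $e$. By the Gysin triangles [MVW, 15.15], the motive of $Y$ is a successive extension of motives $M(Z)(j)[j]$. Here $Z$ runs over the $j$-fold intersections of boundary components, for $j\ge0$. Duality for the smooth projective variety $Z$ gives
$$\operatorname{Hom}(\mathbb Q[1],M(Z)(j)[j])=\mathrm{CH}^e(Z,j+1)_{\mathbb Q}.$$
By (1), Parshin's conjecture therefore implies $D(Y)=0$. If the boundary is empty, we get $D(Y)\cong\mathrm{CH}_0(Y,1)_{\mathbb Q}$. This proves the "only if" part of (2).

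Now assume either Parshin's conjecture, or that the vanishing condition in (2) holds and $X$ is proper of dimension $\le d$. By Theorem A, $D(X)=0$ if and only if $H(X)$ is finitely generated. We prove finite generation by induction on $\dim X$, allowing $X$ to be disconnected.

For an abstract blow-up $X'\to X$ with centre $Z$ and preimage $Z'$, there is an exact sequence
$$H(X')\oplus H(Z)\to H(X)\to H_0^{WS}(Z',\mathbb Z),$$
and the last group is finitely generated [GS2, Propositions 3.6, 3.9]. If $\dim Z<\dim X$, the cokernel of $H(X')\to H(X)$ is therefore finitely generated, by induction. Taking for $X'$ the disjoint union of the reduced irreducible components reduces us to the case where $X$ is integral.

By [dJ, Theorem 4.1] there is an alteration $Y\to X$, of some degree $N$, with $Y$ as in the first paragraph. If $X$ is proper, then $Y$ is projective. Under either hypothesis, $H(Y)$ is finitely generated.

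By (RG1) there is a blow-up $X'\to X$ with nowhere dense centre over which the strict transform of $Y$ is finite flat of degree $N$. By the transfer, $N$ times the image of $H(X')$ in $H(X)$ lies in the image of $H(Y)$. Hence $NH(X)$ is finitely generated. It contains the divisible group $D(X)=ND(X)$, which must therefore vanish. ∎
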